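\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\co{\colon\thinspace}
\def\ep{\epsilon}
\def\R{\mathbb{R}}

\title{A closing lemma for magnetic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Consider a regular energy level of a Tonelli Hamiltonian on a twisted cotangent bundle of a closed manifold of any dimension $n\geq 2$. We show that a periodic orbit can be made to pass through any given open subset of the level by changing only the magnetic field, by an exact form that is small in the $C^1$ topology. Consequently, for a generic field in any cohomology class, the closed magnetic geodesics of a given speed are dense in their energy level. Where the system is not reversible one may perturb the potential instead of the field. The proofs rest on the fact that every volume-preserving map of a cube has closed $\delta$-pseudo-orbits of length less than $\delta^{-a}$, for a fixed $a<1$ and arbitrarily small $\delta$, and on a count of tangencies between trajectories running in opposite directions.
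\end{abstract}

\maketitle

\section{Introduction}

For a closed manifold $N$ of dimension $n\geq 2$ and a closed two-form $\sigma$ on $N$, let $\omega_\sigma=dp\wedge dx+\pi^*\sigma$ be the twisted symplectic form on $T^*N$, where $\pi\co T^*N\to N$ is the projection. A smooth function $H\co T^*N\to\R$ is \emph{Tonelli} if on each fiber it is superlinear and has positive definite Hessian. We call its Hamiltonian flow with respect to $\omega_\sigma$ the flow of $(H,\sigma)$. When $H=\frac12|p|^2+V$ for some Riemannian metric, this is the motion of a charged particle in the magnetic field $\sigma$ and the potential $V$.

The closing lemma of Pugh and Robinson \cite{Pu},\cite{PR} produces a periodic orbit near any point of a compact regular energy level by a $C^1$-small change of the Hamiltonian vector field. The new system, however, no longer describes a charged particle. A change of the field or of the potential near a point of $N$ acts on every trajectory passing over that point, whatever its direction, so it cannot be confined to a small ball in phase space. For this reason the closing problem \emph{within} the class of magnetic flows has remained open. We solve it here, in the same topology as Pugh's. Unless stated otherwise, all data are smooth.

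\begin{theorem}\label{generic} Let $N$ be a closed manifold of dimension at least two and let $\sigma$ be a closed two-form on $N$.
\begin{itemize}
\item[(i)] Let $E$ be a regular value of a Tonelli Hamiltonian $H$. For a residual set of one-forms $\alpha$ of class $C^2$, the periodic orbits of $(H,\sigma+d\alpha)$ of energy $E$ are dense in $H^{-1}(E)$.
\item[(ii)] Fix a Riemannian metric and $E\in\R$, and suppose that $\sigma$ does not vanish identically on any nonempty open set. For a residual set of $V\in C^2(N)$, the periodic orbits of $(\frac12|p|^2+V,\sigma)$ of energy $E$ are dense in their energy level.
\end{itemize}
\end{theorem}

Nothing is assumed about the topology of $N$, the cohomology class of $\sigma$, or the position of $E$ relative to the Ma\~n\'e critical values, and the level need not be of contact type. In particular, for any metric and any speed, a generic field has infinitely many closed magnetic geodesics of that speed. Some genericity is needed even for the existence of one, since the horocycle flow is a magnetic flow.

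Theorem \ref{generic} comes from a local statement. Let $\Sigma=H^{-1}(E)$ and let $z\in\Sigma$ have nonzero velocity $\partial_pH(z)$. By convexity there is exactly one point $\bar z\in\Sigma$ over $\pi(z)$ whose velocity is a negative multiple of that of $z$, and $z\mapsto\bar z$ is a smooth involution. The orbits of $z$ and $\bar z$ project to two curves that are tangent at $\pi(z)$. We say that $z$ is \emph{irreversible} if these curves have different curvature vectors there. For $H=\frac12|p|^2+V$ this means that $\iota_v\sigma\neq0$, where $v$ is the velocity of $z$. A periodic orbit is \emph{nondegenerate} if $1$ is not an eigenvalue of its linearized return map within the energy level.

\begin{theorem}\label{closing} Let $E$ be a regular value of a Tonelli Hamiltonian $H$, and let $z\in H^{-1}(E)$ have nonzero velocity. Let $U\subset T^*N$ and $O\subset N$ be open neighborhoods of $z$ and $\pi(z)$, and let $\ep>0$.
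\begin{itemize}
\item[(i)] There is a smooth one-form $\alpha$ supported in $O$, with $\|\alpha\|_{C^2}<\ep$, such that $(H,\sigma+d\alpha)$ has a nondegenerate periodic orbit of energy $E$ which meets $U$.
\item[(ii)] If $z$ is irreversible, there is a smooth function $V$ supported in $O$, with $\|V\|_{C^2}<\ep$, such that $(H+V,\sigma)$ has a nondegenerate periodic orbit of energy $E$ which meets $U$.
\end{itemize}
\end{theorem}

Part (ii) says nothing about reversible systems, such as Riemannian geodesic flows; our argument uses irreversibility in an essential way. In part (i) it is obtained by a preliminary change of the field.

\begin{proof}[Proof of Theorem \ref{generic} from Theorem \ref{closing}]
Let $U$ range over a countable basis of connected, relatively compact open subsets of $T^*N$. Nondegenerate periodic orbits persist, at the same energy, under the $C^2$-small perturbations in question.

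For (i), suppose that $U$ meets $H^{-1}(E)$. The set of $\alpha$ for which a nondegenerate periodic orbit of energy $E$ meets $U$ is open. It is dense by Theorem \ref{closing}(i), because smooth forms are dense and points of nonzero velocity are dense in a regular level. Intersect these sets over $U$.

For (ii), consider the open set of those $V$ for which either the energy level misses $\overline U$, or a nondegenerate periodic orbit of energy $E$ meets $U$. Suppose that the level of $V$ meets $\overline U$. After adding a small constant to $V$, we can assume that $E$ is an interior point of the interval of values of the Hamiltonian on $U$. We may then make $V$ smooth and $E$ regular by further small changes. Points with $\iota_v\sigma\neq 0$ are dense in the resulting level, so Theorem \ref{closing}(ii) applies. Thus our open set is dense, and we again intersect over $U$.
\end{proof}

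\subsection{Related work}
The difficulty caused by perturbations that are not local in phase space was pointed out, for geodesic flows, in \cite[\S10]{PR}. Rifford \cite{Ri} closed geodesics in all dimensions by conformal changes that are small in $C^1$, which makes the change in the vector field small only in $C^0$. On surfaces, $C^\infty$ closing lemmas for geodesic flows have recently appeared \cite{LL},\cite{Sur}, following Irie's theorem on three-dimensional Reeb flows \cite{Ir}. Orbits of an Aubry set can be closed by $C^2$-small potentials \cite{FR},\cite{Aub}; there one benefits from the fact that the projected orbits do not cross. From \cite{Ri} and \cite{FR} we take the device of steering a trajectory by a control and then extending the force to a thin tube around it.

For magnetic flows, the Kupka--Smale theorem and Franks' lemma are due to Miranda on surfaces (see \cite{Mi}) and to Arbieto and Castro \cite{AC} in general. We know of no earlier closing lemma that applies to all magnetic flows in Pugh's topology. The existence of closed magnetic geodesics, a problem promoted by Arnold \cite{Ar}, has mostly been studied by variational methods; see \cite{Co},\cite{Me},\cite{ABM}. These require no perturbation, but they do not give density in the energy level. Nondegeneracy of periodic orbits for generic potentials is treated in \cite{Be}; we need only an easy special case, which we prove.

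Three of our tools are adapted from elsewhere. Proposition \ref{graph} is a ball-growing argument of the kind used in \cite{LR},\cite{Se}. Proposition \ref{linear} is a form of the linear algebra underlying the classical closing lemma \cite{PR},\cite{Mai}. Proposition \ref{tangent} is an elementary relative of the counts of tangent circles in \cite{Wo}.

\subsection{Summary of the proof}
A jump of size $\delta$ in a pseudo-orbit can be removed by forces supported in tubes in $N$ whose radius is of order $\delta$. The force must be switched off wherever another strand of the pseudo-orbit passes through a tube. A transverse strand costs a portion of order $\delta$ of the tube, so we want a closed pseudo-orbit whose duration is much less than $1/\delta$. Poincar\'e recurrence gives only $\delta^{-(2n-2)}$. By allowing many jumps and using the isoperimetric inequality we obtain $\delta^{-a}$ with $a<1$.

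Nearly parallel strands cost more. If many of them are close together in phase space, though, we can take a shortcut. Once no profitable shortcut remains, these strands are distributed like a set of dimension less than one, and their total cost is small.

The hardest strands are those that run the opposite way and touch the tube tangentially. Each costs about $\sqrt\delta$, and they offer no shortcuts, so we cannot avoid them all. We show that one can avoid those that touch very many tubes. The others are allowed to feel the force, and they acquire new jumps of size $\delta^{1+\gamma}$ for a fixed $\gamma>0$. We repeat the construction for the new jumps. After a bounded number of generations the jumps have size $\delta^2$, and then every strand can be avoided.

\subsection{Outline of the paper}
Section \ref{gens} contains the existence of short pseudo-orbits and the linear algebra. Section \ref{local} studies how trajectories meet over a small coordinate chart, and chooses the places where jumps will be removed. Section \ref{remove} removes the jumps and proves Theorem \ref{closing}.

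\section{Generalities on pseudo-orbits}\label{gens}

\begin{prop}\label{graph} Let $\mu$ be a probability measure on the vertices of a finite directed graph, with $2^{-k}\leq\mu(v)\leq\frac12$ for every vertex $v$. If the graph has no directed cycle of length at most $2k+2$, then there are disjoint sets $X,Y$ of vertices, each of measure at least $\frac1{20}$, with no edge from $X$ to $Y$.
\end{prop}

\begin{proof} Suppose not. Writing $X^+$ for the union of $X$ and its successors, we then have $\mu(X^+)>\frac{19}{20}$ whenever $\mu(X)\geq\frac1{20}$. Let $B_j(v)$ be the set reached from $v$ in at most $j$ steps, and call $v$ slow if $\mu(B_k(v))<\frac1{20}$.

Start with $X=\varnothing$. If a slow vertex $v$ lies outside $X^+$, the numbers $\mu(B_j(v)\setminus X^+)$ cannot double $k$ times, so
\[ \mu(B_{j+1}(v)\setminus X^+)\leq2\mu(B_j(v)\setminus X^+)\]
for some $j<k$. Replace $X$ by $X\cup B_j(v)$. This preserves the inequality $\mu(X^+)\leq2\mu(X)$ and increases $\mu(X)$ by less than $\frac1{20}$. Hence $\mu(X)$ never reaches $\frac1{20}$, for at the first such moment we would have $\mu(X^+)\leq\frac15$. When the process ends, all slow vertices lie in $X^+$, so they have measure at most $\frac1{10}$.

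The same holds in the reversed graph, so some vertex is slow in neither. Its forward and backward balls of radius $k+1$ both have measure greater than $\frac{19}{20}$. They therefore share a second vertex, which gives a cycle of length at most $2k+2$.
\end{proof}

Let $Q=[0,1]^d$ with $d\geq2$, let $P\co Q\to Q$ be an almost everywhere defined invertible map preserving Lebesgue measure $|\cdot|$, and let $\tau\co Q\to[1,\infty)$ be integrable. A \emph{closed $\delta$-chain} is a sequence $x_0,\ldots,x_q=x_0$, with $q\geq1$, such that $|Px_i-x_{i+1}|\leq\delta$ for all $i$. Its \emph{duration} is $T=\sum_{i<q}\tau(x_i)$.

\begin{prop}\label{short} There is $a\in(0,1)$, depending only on $d$, such that for all $P$ and $\tau$ as above there are closed $\delta$-chains with $T\delta^a$ arbitrarily small.
\end{prop}

\begin{proof} In this proof the constants $c,C,A$ depend only on $d$. For $W\subset Q$ put
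\[ m(W)=\int_W\tau,\qquad \lambda(W)=|W\setminus P^{-1}W|=|P^{-1}W\setminus W|=|W\setminus PW|,\]
and let $\mathrm{Per}(W)$ be the perimeter of $W$ in $\R^d$. Let $h$ be large. Suppose that, for every $\delta\in[h^{-A},h^{-A/2}]$,
\begin{equation}\label{nochain} \text{there is no closed $5\delta$-chain of duration at most }\frac{(\log h)^2}{h\delta}.\end{equation}
We will contradict this for a suitable $A$ and all large $h$. That proves the proposition for any $a>1-\frac1A$.

We first show how to cut a set in two. Let $\delta$ be in the above range and put $t=1/(h\delta)$. Suppose that $W$ has finite perimeter, $|W|\geq C\delta^d$, and $\lambda(W)\leq m(W)/t$. We claim that there is a partition $W=W^-\sqcup W^+$ with
\begin{equation}\label{cut}\begin{gathered} |W^\pm|\geq c|W|,\qquad \lambda(W^\pm)\leq 4m(W)/t,\\ \mathrm{Per}(W^-)+\mathrm{Per}(W^+)\leq \mathrm{Per}(W)+Ch\,m(W).\end{gathered}\end{equation}

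By a \emph{path} we mean a sequence $x_0,\ldots,x_{q-1}$, $q\geq 1$, with $|Px_i-x_{i+1}|<2\delta$. It starts at $x_0$, ends at $Px_{q-1}$, and has duration $\sum\tau(x_i)$. Divide $Q$ into equal cubes of diameter between $\delta/2$ and $\delta$. Choose a family of these, pairwise at least $2\delta$ apart, which carries a definite proportion of $|W|$, and discard the members carrying less than half the average. Give each remaining cube a weight proportional to the volume of its intersection with $W$. The normalized weights lie between $c\delta^d$ and $\frac12$. Draw an edge from one cube to another if a path of duration less than $t$ starts within $2\delta$ of the first and ends within $2\delta$ of the second. A cycle of length $k$ gives a closed $5\delta$-chain of duration at most $kt$. So (\ref{nochain}) and Proposition \ref{graph} give two unions of cubes $X,Y$, at least $2\delta$ apart, with no edge from $X$ to $Y$ and with $|X\cap W|,|Y\cap W|\geq c|W|$.

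Define $v\co Q\to[0,t]$ as follows. On the open $\delta$-neighborhood of $X$ let $v=0$. Elsewhere, let $v(y)$ be the smaller of $t$ and the infimum of the durations of paths that start at distance less than $2\delta$ from $X$ and end at distance less than $\delta$ from $y$. Then $v$ is upper semicontinuous, and $v=t$ on the open $\delta$-neighborhood of $Y$. Let $v^*(x)$ and $v_*(x)$ be the supremum and infimum of $v$ on the open $\delta$-ball about $x$ in $Q$. Appending $x$ to a path shows that $v^*(Px)\leq v_*(x)+\tau(x)$. Since $P$ preserves measure,
\[ \int_W(v^*-v_*)\leq m(W)+t\lambda(W)\leq2m(W).\]
Extend $v$ to $\R^d$ using the nearest-point projection to $Q$, and mollify it at scale $\delta$. The resulting smooth function $u$ satisfies $v_*\leq u\leq v^*$ and $|\nabla u|\leq C(v^*-v_*)/\delta$ on $Q$. In particular $u=0$ on $X$, $u=t$ on $Y$, and $u\circ P\leq u+\tau$.

For $0<s<t$ let $W^-=W\cap\{u<s\}$ and $W^+=W\setminus W^-$. Both $\lambda(W^-)$ and $\lambda(W^+)$ are at most
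\[ \lambda(W)+|\{x\in W: u(x)<s\leq u(Px)\}|,\]
and the mean of the last term over $s$ is at most $m(W)/t$. For almost every $s$, the sum of the perimeters of $W^\pm$ exceeds $\mathrm{Per}(W)$ by at most twice the area of the part of $\{u=s\}$ consisting of density points of $W$ \cite[Chapter 16]{Mag}. By the coarea formula the mean of this area is at most $t^{-1}\int_W|\nabla u|\leq Ch\,m(W)$. Choosing $s$ so that both quantities are at most three times their means gives (\ref{cut}).

Now let $J$ be the least integer with $(1-c)^{-J/d}\geq h^2$, so that $J\leq C\log h$. Starting from $W_0=Q$ we construct sets $W_0\supset\cdots\supset W_J$ with
\[ c^j\leq|W_j|\leq(1-c)^j,\qquad \lambda(W_j)\leq4^jh^{1-A}m(Q).\]
To cut $W_j$, take $\delta=4^jh^{-A}m(Q)/m(W_j)$, which makes $m(W_j)/t=4^jh^{1-A}m(Q)$. If $A$ is large enough and then $h$ is large, this $\delta$ is in the permitted range and $|W_j|\geq C\delta^d$. By the last inequality in (\ref{cut}) we can choose $W_{j+1}$ among the two pieces so that
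\[ \frac{\mathrm{Per}(W_j)+C(J-j)h\,m(W_j)}{|W_j|}\]
does not increase with $j$. The isoperimetric inequality then gives
\[ h^2\leq|W_J|^{-1/d}\leq\frac{\mathrm{Per}(W_J)}{|W_J|}\leq2d+CJh\,m(Q),\]
which is false for large $h$.
\end{proof}

Given a basis of $\R^d$, we write $\|\cdot\|$ for the maximum norm in that basis, and $[x,x']$ for the smallest rectangle with sides parallel to the basis which contains $x$ and $x'$. Its diameter is $\|x-x'\|$. The Euclidean norm is still denoted $|\cdot|$.

\begin{prop}\label{linear} Let $(A_j)$ be an infinite sequence of linear isomorphisms of $\R^d$ and let $\ep_1>0$. There are a basis of $\R^d$ and a finite set $\mathcal W$ of indices with the following property, where $m_j=\min_{\|u\|=1}|A_ju|$. Every $v\in\R^d$ is a sum $\sum_{j\in\mathcal W}v_j$ such that $|A_jv_j|\leq\ep_1m_j\|v\|$ and all partial sums lie within $\ep_1\|v\|$ of $[0,v]$.
\end{prop}

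\begin{proof} We claim that for any $M$ and $\eta>0$ there are a basis $e_1,\ldots,e_d$, disjoint sets $\mathcal W_1,\ldots,\mathcal W_d$ of $M$ indices each, and vectors $u_j$, such that
\[ \|u_j-e_k\|<\eta,\qquad |A_ju_j|\leq2m_j\qquad(j\in\mathcal W_k).\]
Given this, write $v=\sum_kc_k\frac1M\sum_{j\in\mathcal W_k}u_j$ and put $v_j=c_ku_j/M$. The $c_k$ differ from the coordinates of $v$ by $O(\eta\|v\|)$, so the proposition follows for small $\eta$ and large $M$.

We prove the claim by induction on $d$. Rescale each $A_j$ so that its least singular value is $1$, and pass to a subsequence along which the singular vectors in the domain converge and the singular values converge in $[1,\infty]$. For the $p\geq 1$ singular values that stay bounded, scale the singular vectors $f_{1,j},\ldots,f_{p,j}$ so that $|A_jf_{k,j}|=1$. They converge to a basis $f_1,\ldots,f_p$ of a subspace $F$. If $v_j\to v$, then $|A_jv_j|\to\infty$ when $v\notin F$, while $\liminf|A_jv_j|\geq\max|c_k|$ when $v=\sum c_kf_k$.

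Apply the inductive hypothesis to the induced maps $\R^d/F\to(A_jF)^\perp$. Lift the resulting basis to vectors $e_{p+1},\ldots,e_d$, and lift the finitely many vectors $u_j$ so that $A_ju_j\perp A_jF$. Put $e_k=\Lambda f_k$ for $k\leq p$. If $\Lambda$ is large then the lifts still satisfy $\|u_j-e_k\|<\eta$, and for these indices $m_j$ is at least the corresponding number for the quotient. With $\Lambda$ fixed we have $\liminf m_j\geq\Lambda$. So for $k\leq p$ we can take $\mathcal W_k$ to consist of sufficiently large indices, and $u_j=\Lambda f_{k,j}$.
\end{proof}

\section{Trajectories over a small chart}\label{local}

From now on we work in the setting of Theorem \ref{closing}, with $\ep<1$. Let $d=2n-2$, let $a$ be given by Proposition \ref{short}, and put
\[ a'=\frac{1+a}2,\qquad \gamma=\frac{1-a}8,\qquad c_0=2^{1/a'}-2>0.\]
Fix an integer $k_0$ with $(1+\gamma/2)^{k_0}\geq2$.

Choose coordinates $(t,y)\in\R\times\R^{n-1}$ in $O$, centered at $\pi(z)$, in which the velocity of $z$ is a positive multiple of $\partial_t$. After translating the fibers by a local primitive of $\sigma$, we have $\omega_\sigma=dp_t\wedge dt+d\eta\wedge dy$. Both kinds of perturbation will be given by a function $f(t,y)$: we take $\alpha=f\,dt$ in part (i) of the theorem and $V=f$ in part (ii). It is enough to make $f$ small in $C^2$. Near $z$ (sign $+$) and near $\bar z$ (sign $-$) the energy level is a graph over $(t,y,\eta)$, and the orbits, parametrized by $t$, solve
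\begin{equation}\label{ode} y'=K_\eta,\qquad\eta'=-K_y-K_sf_y,\end{equation}
where $K=K^\pm(t,y,\eta,s)$ is evaluated at $s=f(t,y)$. In case (ii), $p_t=-K$ is the solution of $H=E-s$. In case (i), $K(\cdot,s)=K(\cdot,0)-s$ with the same $K(\cdot,0)$. In both cases $K_s\neq0$, and $\pm K^\pm_{\eta\eta}$ is positive definite.

Irreversibility of $z$ means that the solutions through $z$ and $\bar z$ have different values of $y''(0)$. In case (i), $f$ changes the difference of these values by $-(K^+_{\eta\eta}-K^-_{\eta\eta})f_y(0)$. So after an arbitrarily small preliminary perturbation, which we absorb into $\sigma$, we may assume in both cases that $z$ is irreversible.

Let $\Omega\subset\Sigma$ be the union of the orbits that meet $U$. This set is open, so its boundary is nowhere dense. Moving $z$ slightly and choosing the chart anew, we may assume that $\bar z\notin\partial\Omega$. Until the last paragraph of Section \ref{remove} we suppose that $\bar z\in\Omega$.

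\subsection{Passages}
Let $0<\ell<r$ be small. On the $+$ side $t$ increases along the flow, and on the $-$ side it decreases. Accordingly, let $S^+(r)\subset\{t=0\}$ and $S^-(r)\subset\{t=\ell\}$ be the open balls of radius $r$, in the coordinates $(y,\eta)\in\R^d$, about the orbits of $z$ and $\bar z$. Put $S(r)=S^+(r)\cup S^-(r)$ and $S=S(r)$.

Call $f$ \emph{admissible} if it is smooth and supported in the part of the chart where $0<t<\ell$, if $\|f\|_{C^2}\leq1$, and if $\|f\|_{C^1}$ is sufficiently small. A \emph{passage} for $f$ is a solution of (\ref{ode}) on $[0,\ell]$ whose \emph{entry point}, at $t=0$ or $t=\ell$ according to the side, lies in $S$. Its other endpoint is its \emph{exit point}. We denote a passage by its $y$-component.

If $r$ is small, then for admissible $f$ every orbit through $S$ meets $U$, and the following hold with constants independent of $r,\ell$ and $f$.
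\begin{itemize}
\item[(P1)] If $g$ is the difference of two passages on the same side whose entry points are at distance $\theta$, then $C^{-1}\theta\leq|g|+|g'|\leq C\theta$ and $|g''|\leq C\theta$ on $[0,\ell]$.
\item[(P2)] Passages have bounded second derivatives, and there is a unit vector $e$ such that $\langle c_+''-c_-'',e\rangle\geq C^{-1}$ whenever $c_\pm$ are passages on the two sides.
\end{itemize}
Indeed, (P1) follows from Gronwall's inequality and the invertibility of $K_{\eta\eta}$, since by (\ref{ode}) $y''$ is a uniformly Lipschitz function of $(y,\eta)$. Property (P2) is irreversibility.

For $x\in S$ near the center and $t\in[0,\ell]$, consider the unperturbed passage entering at $x$. Let $\iota_t(x)$ be the entry point of the unperturbed passage on the other side with the same $y(t)$ and $y'(t)$. Each $\iota_t$ is a diffeomorphism onto its image, and it maps $S(r')$ into $S(C(r'+\ell))$. Choose $r\gg r_0\gg r_1\gg\cdots\gg r_{k_0}\gg\ell$, so that $\iota_t(S(r_k))\subset S(r_{k-1})$. A passage is \emph{central} if it enters in $S(r_0)$. In what follows $C$ denotes constants depending only on the choices made so far.

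\begin{prop}\label{meet} Let $f$ be admissible, let $c$ be a central passage, and let $R>0$ be small.
\begin{itemize}
\item[(i)] If $\tilde c$ is a passage on the same side, and the entry points are at distance $\theta\geq CR$, then $\{t:|c-\tilde c|\leq R\}$ lies in an interval of length $CR/\theta$.
\item[(ii)] Consider an orbit arc of duration at most $1$ which contains no interior point of a passage. The set of $t$ for which its projection contains a point $(t,y)$ with $|y-c(t)|\leq R$ lies in $C$ intervals of length $CR$.
\item[(iii)] Let $b$ be a passage on the other side which comes within $R$ of $c$. Let $\theta=\theta(b,c)$ be the least power of $2$, not less than $\sqrt R$, such that at some time $|b-c|\leq R$ and $|b'-c'|\leq\theta$. Then $\{t:|b-c|\leq R\}$ lies in a union $J(b,c)$ of $C$ intervals, of total length at most $CR/\theta$, on which
\begin{equation}\label{touch} |b-c|\leq C\theta^2,\qquad|b'-c'|\leq C\theta.\end{equation}
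\end{itemize}
\end{prop}

\begin{proof} (i) Let $g=c-\tilde c$. If $|g(t_0)|\leq R$ then $|g'(t_0)|\geq\theta/C$ by (P1). As $\ell$ is small, $g'$ differs from $g'(t_0)$ by at most $\frac12|g'(t_0)|$ throughout $[0,\ell]$.

(ii) Near $\pi(z)$, projected orbits have bounded acceleration, and their speeds are bounded above and below. A point of the level over the $R$-neighborhood of $c$ whose velocity is sufficiently nearly parallel to $\pm\partial_t$, in terms of $r$ alone, lies on a passage. Since $r_0\ll r$, our arc therefore makes an angle bounded below with the graph of $c$ whenever it is close to it.

(iii) Let $g=b-c$, and let $t_0$ be a time as in the definition of $\theta$. By (P2), $|g(t)|\geq C^{-1}(t-t_0)^2-\theta|t-t_0|-R$. So all times with $|g|\leq R$ lie in an interval $|t-t_0|\leq C\theta$, on which (\ref{touch}) holds. If $\theta<2\sqrt R$ we take this interval. Otherwise $|g'|>\theta/2$ whenever $|g|\leq R$. Split the interval into $C$ pieces on each of which $g'$ varies by at most $\theta/4$, and argue on each piece as in (i).
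\end{proof}

The next statement is the reason that tangencies can be dealt with.

\begin{prop}\label{tangent} Let $f$ be admissible and $R$ small. Let $\mathcal C$ be a finite family of central passages on one side, and $\mathcal B$ a finite family of passages on the other. For $b\in\mathcal B$ let $J_\theta(b)$ be the union of the $J(b,c)$ over those $c\in\mathcal C$ with $\theta(b,c)=\theta$. Call a pair $(b,c)$ \emph{crowded} if $|J_{\theta(b,c)}(b)|\geq R^{2\gamma}$. Then:
\begin{itemize}
\item[(i)] For each $b$, the union of the $J(b,c)$ over uncrowded pairs has measure at most $CR^{2\gamma}\log(1/R)$.
\item[(ii)] For each $c$, the union of the $J(b,c)$ over crowded pairs has measure at most $C(\#\mathcal C)R^{1-4\gamma}\log(1/R)$.
\end{itemize}
\end{prop}

\begin{proof} There are at most $C\log(1/R)$ values of $\theta$, which gives (i). For (ii), fix $c$ and $\theta$, and put $u=R^{2\gamma}/4$. Say that two passages \emph{touch} at a time when (\ref{touch}) holds. For $\hat c\in\mathcal C$, let $Y(\hat c)$ be the set of times $t$ at which $c$ is touched by some $b\in\mathcal B$ that also touches $\hat c$ at a time $s$ with $|s-t|\geq u$. We claim that
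\begin{equation}\label{common} |Y(\hat c)|\leq C\theta/u.\end{equation}

Take two such configurations $(t,b,s)$ and $(\tilde t,\tilde b,\tilde s)$, with $\Delta=|t-\tilde t|$ at least a large multiple of $\theta$, and let $g=b-\tilde b$. Applying (P2) to $\tilde b-c$ between $\tilde t$ and $t$ gives
\[ |g(t)|\leq C\Delta^2,\qquad C^{-1}\Delta\leq|g'(t)|\leq C\Delta,\]
with constants independent of $\ell$. By (P1) and the smallness of $\ell$, the derivative $g'$ stays within $\frac12|g'(t)|$ of $g'(t)$. Hence
\[ |g(s)|\geq C^{-1}u\Delta-C\Delta^2,\qquad|g'(s)|\leq C\Delta.\]
The second inequality gives $|\tilde b'(s)-\hat c'(s)|\leq C\Delta$. By (P2), applied now to $\tilde b-\hat c$, we get $|s-\tilde s|\leq C\Delta$ and then $|\tilde b(s)-\hat c(s)|\leq C\Delta^2$. Thus $|g(s)|\leq C\Delta^2$, and so $\Delta\geq u/C$. Any two points of $Y(\hat c)$ are therefore at distance at most $C\theta$ or at least $u/C$, which proves (\ref{common}).

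Let $X$ be the union of the $J(b,c)$ over crowded pairs with $\theta(b,c)=\theta$. If $t\in X$ comes from $b$, then the part of $J_\theta(b)$ at distance at least $u$ from $t$ has measure at least $2u$. Each $\hat c$ contributes at most $CR/\theta$ to it, so $t\in Y(\hat c)$ for at least $u\theta/(CR)$ members $\hat c$ of $\mathcal C$. Integrating over $X$ and using (\ref{common}), we obtain $|X|\leq C(\#\mathcal C)R/u^2$. Now sum over $\theta$.
\end{proof}

\begin{prop}\label{steer} Let $f$ be admissible, let $c$ be a central passage entering at $x'$, and let $x$ be close to $x'$. Let $\psi\co[0,\ell]\to[0,1]$ be smooth with $\int\psi\geq\ell/4$. There is a control $w(t)=\psi(t)(w_0+w_1t/\ell)$, with $|w_0|+|w_1|\leq C|x-x'|$, such that the solution of (\ref{ode}) with $f_y$ replaced by $f_y+w(t)$ which enters at $x$ has the same exit point as $c$. This solution stays within $C|x-x'|$ of $c$.
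\end{prop}

\begin{proof} We treat the $+$ side, the other being the same with $t$ reversed. Let $(\Delta y,\Delta\eta)$ be the difference between the controlled and uncontrolled solutions entering at $x$. With $A=K_{\eta\eta}(z)$ and $\nu=K_s(z)$,
\[ \Delta y'=(A+O(r))\Delta\eta+O(|\Delta y|),\qquad \Delta\eta'=-(\nu+O(r))w+O(|\Delta y|+|\Delta\eta|).\]
Thus the continuous map $(w_0,w_1)\mapsto(\ell^{-2}\Delta y(\ell),\ell^{-1}\Delta\eta(\ell))$ differs by $O(r)(|w_0|+|w_1|)$ from the linear map
\[ (w_0,w_1)\mapsto-\frac\nu\ell\left(A\int_0^\ell(1-t/\ell)w\,dt,\ \int_0^\ell w\,dt\right).\]
The Gram matrix of the functions $1$ and $t/\ell$ with respect to $\psi\,dt/\ell$ is bounded below by an absolute constant, because $0\leq\psi\leq1$ and $\int\psi\geq\ell/4$. So the linear map has a uniformly bounded inverse. For small $r$, Brouwer's theorem shows that every small change of the exit point is attained by a control of comparable size. The change required is at most $C|x-x'|$.
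\end{proof}

\begin{prop}\label{nondeg} Suppose that the system defined by an admissible $f$ has a periodic orbit containing a central passage. Then an arbitrarily $C^2$-small smooth change of $f$ in the chart makes this orbit nondegenerate.
\end{prop}

\begin{proof} Let $c$ be the passage. Letting $R\to0$ in Proposition \ref{meet}, we find an interval over which the graph of $c$ misses the projection of the rest of the orbit. Let $\psi\geq0$ be a nonzero bump function supported in this interval. Add to $f$ the function $\frac\mu2\psi(t)|y-c(t)|^2$, cut off near the graph. The orbit persists, and the linearized equation for $\Delta\eta'$ acquires the term $-\mu\psi K_s\Delta y$. The linearized return map $P_\mu$ is thus an entire function of $\mu\in\mathbb C$.

Along a complex solution, the derivative of $\mathrm{Im}(\overline{\Delta y}\cdot\Delta\eta)$ is $-(\mathrm{Im}\,\mu)\psi K_s|\Delta y|^2$, and the rest of the return map, being real and symplectic, preserves this quantity. So if $\mu=\sqrt{-1}$, a periodic solution has $\Delta y=0$ on an interval. Then $\Delta\eta=0$ there, since $K_{\eta\eta}$ is invertible. Hence $\det(P_\mu-1)$ does not vanish identically, and it is nonzero for arbitrarily small real $\mu$.
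\end{proof}

\subsection{Boxes}\label{boxes}
In view of Proposition \ref{nondeg} we may assume that no point of $S(r_0)$ is periodic for the unperturbed flow. Let $P$ be the unperturbed first return map to $S$. It is defined almost everywhere and preserves $dy\,d\eta$. We fix a small $\kappa>0$ and then a much smaller $\ep_1>0$. How small they must be depends only on $\ep$, $a$ and the constants $C$ above, and will be seen in Section \ref{remove}.

\begin{dfn}\label{boxdef} A \emph{box of height $k$} centered at $x_0\in S^\pm(r_k)$, where $0\leq k\leq k_0$, consists of the following data.
\begin{itemize}
\item[(a)] A basis of $\R^d$ and a finite set $\mathcal W$ of positive integers, called \emph{windows}, satisfying the conclusion of Proposition \ref{linear} for $\ep_1$ and $A_j=DP^j(x_0)$. We put $J=\max\mathcal W$.
\item[(b)] A closed $\|\cdot\|$-ball $B$ about $x_0$, called the \emph{core}, and the open ball $D$ of twice the radius. We require that the orbits of points of $\overline D$ avoid $\partial S$ up to their $J$th return, that the sets $P^j(\overline D)$, $0\leq j\leq J$, be disjoint, and that they lie in $S^\pm(r_k)$ for $j\in\mathcal W\cup\{0\}$. We also require that $|DP^j(x)u-A_ju|\leq\frac14|A_ju|$ for $x\in D$, $j\in\mathcal W$ and all $u$.
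\item[(c)] If $k>0$: finitely many boxes of height $k-1$, called \emph{children}, and for each window $j$ a finite union $I_j\subset(0,\ell)$ of closed intervals, with $|I_j|\geq\frac34\ell$. We require that, for $x\in\overline D$ and $t\in I_j$, the point $\iota_t(P^jx)$ be interior to the core of some child. If $k=0$ we put $I_j=[\ell/8,7\ell/8]$.
\end{itemize}
We write $B^*=\bigcup_{0\leq j\leq J}P^j(B)$.
\end{dfn}

\begin{prop}\label{boxexist} Almost every point of $S(r_k)$ is the center of a box of height $k$.
\end{prop}

\begin{proof} We use induction on $k$. For $k>0$ let $G$ be the union of the interiors of the cores of all boxes of height $k-1$. It is open and of full measure in $S(r_{k-1})$. By Fubini's theorem, almost every $x\in S(r_k)$ has the property that $\iota_t(x)\in G$ for almost every $t$. For $k=0$ no such property is needed.

Almost every $x_0\in S^\pm(r_k)$ has an orbit which avoids $\partial S$ and returns infinitely often to $S^\pm(r_k)$, always at points with this property. Apply Proposition \ref{linear} to the derivatives at these returns. For each window choose $I_j$ so that $\iota_t(P^jx_0)\in G$ for all $t\in I_j$. By compactness, finitely many boxes of height $k-1$ cover these points with the interiors of their cores; these are the children. Since $x_0$ is not periodic, all remaining conditions hold when $D$ is small enough.
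\end{proof}

Fix one box of height $k_0$, and consider the finite tree consisting of it and its descendants. Give the root the exponent $1$, and give each box in the $k$th generation an exponent slightly larger than $(1+\gamma/2)^k$, so that all exponents are distinct. Number the boxes so that the exponents are $1=\beta_1<\beta_2<\cdots<\beta_q$. We then have
\begin{equation}\label{expo}\begin{gathered} \beta_i<\beta_l\leq(1+\gamma)\beta_i\quad\text{if box $l$ is a child of box $i$},\\ \beta_i\geq2\quad\text{if box $i$ has height }0.\end{gathered}\end{equation}
Different boxes, and their iterates, are allowed to overlap.

\section{Removing the jumps}\label{remove}

A \emph{loop} for an admissible $f$ is a finite cyclic sequence of orbit arcs of the corresponding system, each running from $S$ to its first return to $S$. Between consecutive arcs there is a \emph{visit}, consisting of an arrival point $x$ and a departure point $x'$. The passage of the visit is the one entering at $x'$. If $x\neq x'$ the visit is a \emph{jump}, of size $|x-x'|$. The duration of a loop is the sum of the durations of its arcs, and is bounded below by a positive constant.

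A \emph{$\delta$-loop} is a loop for $f=0$ which contains a central passage and in which every jump, for some $i$, has size at most $\delta^{\beta_i}$ and lies within $\sqrt\delta$ of $B_i^*$.

\begin{prop}\label{main} There is $\ep_0>0$ with the following property. If there is a $\delta$-loop of duration $T$ with $T\delta^a\leq\ep_0$, then at least one of the following holds:
\begin{itemize}
\item[(i)] For some admissible $f$ with $\|f\|_{C^2}<\ep$, there is a periodic orbit containing a central passage.
\item[(ii)] For some $\delta'\geq2\delta$, there is a $\delta'$-loop of duration $T'$ with $T'(\delta')^a\leq T\delta^a$.
\end{itemize}
\end{prop}

\begin{proof} Since durations are bounded below, $\delta$ is small when $\ep_0$ is. The symbols $O(\cdot)$ and $o(\cdot)$ refer to $\ep_0\to0$. They may depend on the boxes, as may small positive constants denoted $c_1$; the constants $C$ do not. Put $\delta_l=\delta^{\beta_l}$, so that each $\delta_l$ is smaller than its predecessor by a power of $\delta$. A jump has \emph{type $l$} if it has size $O(\delta_l)$ and lies within $O(\sqrt\delta)$ of $B_l^*$. A point of $N$ is \emph{$l$-close} to a set if it is within $c_1\delta_l$ of it.

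Assume that (ii) fails. For $i=1,\ldots,q+1$ we construct a function $f=f_1+\cdots+f_{i-1}$ and a loop $\Gamma$ for $f$, of duration $O(T)$ and containing a central passage, with these properties.
\begin{itemize}
\item[(A)] Every jump of $\Gamma$ has type $l$ for some $l\geq i$.
\item[(B)] For $l<i$ we have $\|f_l\|_{C^1}=O(\delta_l)$ and $|\nabla^2f_l|\leq\ep/2$. Outside a compact set $Z_l\subset\mathrm{supp}\,f_l$ we have $|\nabla^2f_l|=o(1)$. The $Z_l$ are pairwise disjoint.
\item[(C)] For $l<i$, the parts of $\Gamma$ outside its passages are never $l$-close to $\mathrm{supp}\,f_l$. A passage which is somewhere $l$-close to $\mathrm{supp}\,f_l$ satisfies one of the following:
\begin{itemize}
\item[(C1)] It enters within $O(\sqrt\delta)$ of $B_l^*$, and is never $l$-close to $Z_l$.
\item[(C2)] It enters within $O(\sqrt\delta)$ of the core of a child of box $l$, and the times at which it is $l$-close to $\mathrm{supp}\,f_l$ lie in $O(\delta^{-a})$ intervals of total length $O(\delta_l^\gamma)$.
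\end{itemize}
\end{itemize}
By (B), $f$ is admissible and $\|f\|_{C^2}<\ep$. For $i=1$ we take the given loop. For $i=q+1$ there are no jumps, and we have (i). Note that (C) survives, with a smaller $c_1$, if parts of $\Gamma$ are discarded or are moved by $o(\delta_{i-1})$.

We now pass from $i$ to $i+1$, omitting the index $i$ from the data of the $i$th box. Let $P_f$ be the return map for $f$. For $j\leq J$ the map $P_f^j$ is defined near $\overline D$, differs from $P^j$ by $O(\delta)$, and is bi-Lipschitz with constant $O(1)$. A \emph{run} is a sequence of consecutive visits, numbered $0,\ldots,J$, of which the first departs from $D$. All jumps are $O(\delta)$, so the $j$th visit of a run lies near $P^j(\overline D)$, and distinct runs are disjoint. Conversely, following $\Gamma$ backward shows that any visit near $P^j(B)$ is the $j$th visit of a run.

\smallskip\noindent\emph{Step 1: collecting the jumps.} Each jump of type $i$ belongs to a run which starts within $O(\sqrt\delta)$ of $B$. Replace each such run by the true orbit with the same final departure point, and \emph{mark} its initial visit. This moves $\Gamma$ by $O(\delta_i)$. The marked visits have $\|x-x'\|\leq s_0$, where $s_0$ is a constant multiple of $\delta_i$, and all other jumps have types greater than $i$.

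\smallskip\noindent\emph{Step 2: shortcuts.} Put $s=s_0$. To the initial visit $(x,x')$ of each run associate the rectangle $[x,x']$; its diameter in the norm $\|\cdot\|$ is at most $s$. Suppose that $k\geq2$ such rectangles, including a marked one, lie within $\theta$ of that marked one. The $k$ visits cut $\Gamma$ into $k$ pieces. The shortest piece closes up to a loop with one new jump, of norm at most $s'=3s+2\theta$; when $k=2$ we can take $s'=2s+\theta$. If $(s'/s)^{a'}\leq k$, replace $\Gamma$ by this loop, mark the new visit, and replace $s$ by $s'$. Repeat as long as possible.

Each step at least halves the duration and at least doubles $s$, and the product of the duration with $s^{a'}$ never increases. So the process stops, $s$ remains $o(1)$, and the marked visits remain within $O(\sqrt\delta+s)$ of $B$. At the end, for each marked rectangle,
\begin{equation}\label{frost}\begin{gathered}\text{every other rectangle is at distance greater than }c_0s,\\ \text{and at most }(3+2\theta/s)^{a'}\text{ rectangles are within distance }\theta.\end{gathered}\end{equation}

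\smallskip\noindent\emph{Step 3: the bound $s=O(\delta_i)$.} Convert $\Gamma$ to a loop for the unperturbed system by replacing each passage with the unperturbed one having the same exit point. By (C), nothing else needs to change. By (B), the function $f_l$ contributes $O(\delta_l)$ to the displacement of the entry point in case (C1), and $O(\delta_l^{1+\gamma})$ in case (C2). In view of (\ref{expo}), every jump of the converted loop is therefore a sum of boundedly many terms, each of which either has type $l$ for some $l$, or has size $O(s)$ and lies within $O(\sqrt\delta+s)$ of $B$.

Define $\delta'$ by setting $(\delta')^{\beta_i}$ equal to a sufficiently large constant multiple of $s$. If $s/s_0$ is large then so is $\delta'/\delta$, and the converted loop is a $\delta'$-loop. Its duration is $T'=O(T(s_0/s)^{a'})$, so
\[ T'(\delta')^a=O\bigl(T\delta^a(s/s_0)^{a/\beta_i-a'}\bigr).\]
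The last exponent is negative. Since (ii) fails, $s/s_0$ must be bounded. We now return to the unconverted loop $\Gamma$, knowing that $s$ is comparable to $\delta_i$.

\smallskip\noindent\emph{Step 4: spreading the jumps over the windows.} Put $L=\log(1/\delta)$. An orbit starting within $O(Ls)$ of a marked visit follows its run to within $O(Ls)$, which is $o(\delta_l)$ for each $l<i$. By (B) and (C), the integral of $|\nabla^2f|$ along it is $o(1)$. Hence $DP_f^j=DP^j+o(1)$ at such starting points, and for every window $j$,
\begin{equation}\label{deriv} |DP_f^j\,u-A_ju|\leq\tfrac12|A_ju|.\end{equation}

Consider a marked run with initial visit $(x,x')$. Its final departure point is $P_f^J(x'')$ for some $x''=x'+o(s)$. Write $x''-x=\sum_{j\in\mathcal W}v_j$ as in Proposition \ref{linear}, and let $x_j=x+\sum_{j'\leq j}v_{j'}$, with $x_{-1}=x$. Replace the run by the one whose $j$th visit arrives at $P_f^j(x_{j-1})$ and departs from $P_f^j(x_j)$. This moves $\Gamma$ by $O(s)$. The run now has jumps only at the windows, and by (\ref{deriv}) the jump at the window $j$ has size at most $3\ep_1m_js$.

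Do this for every marked run. Let $\mathcal C$ be the family of passages at the windows of marked runs. They are central and all on the same side, and there are $O(\delta^{-a})$ of them.

Let $c\in\mathcal C$ be at the window $j$, and let $\tilde c$ be the $j$th passage of another run, whose rectangle in (\ref{frost}) is at distance $\theta$ from that of the run of $c$. For small $\ep_1$, the two entry points are images under $P_f^j$ of points within $c_0s/4$ of the respective rectangles. These points are at least $\theta/2$ apart. By (\ref{deriv}) and the bi-Lipschitz property, the distance between the entry points is at least
\begin{equation}\label{apart} \tfrac14m_j\theta\quad\text{if }\theta\leq Ls,\qquad\quad c_1\theta\quad\text{in all cases}.\end{equation}

\smallskip\noindent\emph{Step 5: choosing when to apply the force.} Put $\rho_j=\kappa m_js$ and $R=10\max_{j\in\mathcal W}\rho_j$, so that $R$ is comparable to $\delta_i$ and $\delta^{-a}=O(R^{-a})$. Let $\mathcal B$ be the family of passages of $\Gamma$ on the side opposite to $\mathcal C$, and let $\theta_0>0$ be a small constant depending on the box. For $c\in\mathcal C$ at the window $j$, we forbid the following times:
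\begin{enumerate}
\item those outside $I_j$;
\item those at which $c$ is $l$-close to $Z_l$ for some $l<i$;
\item those at which $c$ is within $10\rho_j$ of the $j$th passage of another run;
\item those at which $c$ is within $R$ of any remaining passage on the same side, or of a part of $\Gamma$ outside the passages;
\item those in $J(b,c)$, where $b\in\mathcal B$ and either $(b,c)$ is crowded or $\theta(b,c)\geq\theta_0$; if the box has height $0$, those in $J(b,c)$ for all $b\in\mathcal B$.
\end{enumerate}

The times in (1) have measure at most $\ell/4$, and those in (2) have measure $o(1)$ by (C). For (3), use Proposition \ref{meet}(i), (\ref{frost}) and (\ref{apart}), grouping the runs by the dyadic size of $\theta/s$. The total length of the resulting intervals is at most
\[ C\kappa\sum_{2^k\geq c_0}2^{k(a'-1)}+O(L^{a'-1})\leq C\kappa+o(1).\]
We take $\kappa$ small enough that Proposition \ref{meet}(i) applies here and $C\kappa\leq\ell/4$. The passages in (4) enter at distance at least $c_1$ from the entry point of $c$, so by Proposition \ref{meet}(i) and (ii) the times in (4) have measure $O(\delta^{-a}R)=o(1)$. In (5), the pairs with $\theta(b,c)\geq\theta_0$ contribute $O(\delta^{-a}R)$, and by Proposition \ref{tangent}(ii) the crowded pairs contribute
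\[ O\bigl(R^{1-a-4\gamma}\log(1/R)\bigr)=o(1).\]
If the height is $0$ then $R=O(\delta^2)$ by (\ref{expo}), and all pairs together contribute $O(\delta^{-a}\sqrt R)=o(1)$.

The forbidden times are thus covered by $O(\delta^{-a})$ intervals whose union has measure at most $\ell/2+o(1)$. Put $\lambda=\delta_i^{a'}$, so that $\delta^{-a}\lambda=o(1)$ and $s=o(\lambda)$. We can choose a smooth $\psi_c\co[0,\ell]\to[0,1]$ which vanishes within $\lambda$ of every forbidden time and satisfies
\[ \int\psi_c\geq\ell/4,\qquad\psi_c'=O(\lambda^{-1}),\qquad\psi_c''=O(\lambda^{-2}).\]

\smallskip\noindent\emph{Step 6: the perturbation.} Apply Proposition \ref{steer} to $c$, to $\psi_c$, and to the arrival point of the visit of $c$. We get a control $w_c$ with $|w_c|\leq C\ep_1m_js$, and a controlled solution $\hat c$ from that arrival point to the exit point of $c$. Since $\ep_1\ll\kappa$, it stays within $\rho_j$ of $c$. Fix a cutoff function $\chi$ on $\R^{n-1}$ which equals $1$ on the unit ball and is supported in the ball of radius $2$. Define
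\[ f_i(t,y)=\sum_{c\in\mathcal C}\langle w_c(t),y-\hat c(t)\rangle\,\chi\!\left(\frac{y-\hat c(t)}{\rho_j}\right),\]
where $j$ is the window of $c$. By (3) and (4) the summands have disjoint supports, and each $\hat c$ avoids the supports of the other summands. Along $\hat c$ we have $f_i=0$ and $\partial_yf_i=w_c$. So $\hat c$ is a passage for $f+f_i$, and replacing $c$ by $\hat c$ removes its jump.

We verify (B). Clearly $\|f_i\|_{C^1}=O(s)$. Let $Z_i$ be the union over $c$ of the parts of the supports of the summands where $|y-\hat c(t)|\geq\rho_j$. The curves $\hat c$ have bounded first and second derivatives, while $w_c'=O(s/\lambda)$ and $\rho_jw_c''=O(s^2/\lambda^2)$ are both $o(1)$. It follows that $|\nabla^2f_i|=o(1)$ outside $Z_i$, and that on $Z_i$
\[ |\nabla^2f_i|\leq C\max|w_c|/\rho_j+o(1)\leq C\ep_1/\kappa+o(1)\leq\ep/2,\]
provided that $\ep_1$ was chosen small enough. By (2), $Z_i$ is disjoint from the earlier $Z_l$.

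By (3), (4) and (5), the only parts of $\Gamma$ other than the $\hat c$ which come $i$-close to $\mathrm{supp}\,f_i$ are certain passages $b\in\mathcal B$, and there are none if the height is $0$. Such a passage is $i$-close to the support only at times in the sets $J(b,c)$ of uncrowded pairs with $\theta(b,c)<\theta_0$. By Proposition \ref{tangent}(i), these times lie in $O(\delta^{-a})$ intervals of total length $O(\delta_i^\gamma)$. At one of these times, which is within $o(1)$ of $I_j$, the passages $b$ and $c$ agree in position and slope to within $C\theta_0$. So if $\theta_0$ is small, Definition \ref{boxdef}(c) shows that $b$ enters in the core of a child.

Replace each such $b$ by the passage for $f+f_i$ with the same exit point. As long as the new passage stays within a small multiple of $\delta_i$ of $b$, it meets $\mathrm{supp}\,f_i$ only at the times just described. By Gronwall's inequality it therefore stays within $O(\delta_i^{1+\gamma})$ of $b$ throughout. By (\ref{expo}), the displacement of its entry point is a jump whose type is the index of the child, which is greater than $i$. If the visit already had a jump, the sum has the smaller of the two types.

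We have obtained a loop for $f+f_i$ satisfying (A) with $i+1$ in place of $i$. Condition (C) holds for $l=i$, the passages $\hat c$ being as in (C1) and the new passages $b$ as in (C2). It persists for $l<i$, because all displacements were $O(\delta_i)$. Each modified arc has changed in duration by $o(1)$, so the total duration is still $O(T)$. This completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{closing}]
Let $Q$ be a small cube in the core $B_1$. The unperturbed first return map to $Q$ is invertible almost everywhere and preserves $dy\,d\eta$. Its return time is integrable, because the orbit segments from $Q$ up to their first return sweep out, without overlap, a subset of the compact level $\Sigma$. Apply Proposition \ref{short}, with $\tau$ equal to the return time plus one. Since $\beta_1=1$, we obtain a $\delta$-loop with $T\delta^a\leq\ep_0$.

Apply Proposition \ref{main} repeatedly. Alternative (ii) can occur only finitely often, since it doubles $\delta$ while $T\delta^a$ stays at most $\ep_0$ and $T$ stays bounded below. So alternative (i) eventually holds. The resulting periodic orbit passes through $S$, and hence meets $U$. Proposition \ref{nondeg} makes it nondegenerate.

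There remains the case $\bar z\notin\overline\Omega$, which is easier. Take $r$ and $\ell$ so small that $S^+(r)\subset U$ and $S^-(r)\cap\Omega=\varnothing$. We need only assume that $S^+(r_0)$ contains no periodic point. Use a single box, of height $0$, centered in $S^+(r_0)$, and give it the exponent $1$. The loops occurring in Steps 1--5 then consist of unperturbed arcs in $\Omega$, so they have no passages on the $-$ side. The family $\mathcal B$ is empty, the inequality $\beta_i\geq2$ is not needed, and the argument applies unchanged.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AC} A. Arbieto and F. Castro, \emph{Generic properties of magnetic flows}, arXiv:1601.00935.
\bibitem{Ar} V. I. Arnold, \emph{First steps in symplectic topology}, Russian Math. Surveys \textbf{41} (1986), no. 6, 1--21.
\bibitem{ABM} V. Assenza, G. Benedetti, and L. Macarini, \emph{Periodic magnetic geodesics with every low energy: existence and localization}, arXiv:2609.21931.
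\bibitem{Be} P. Bernard, \emph{Non-degeneracy of closed orbits for generic potentials}, arXiv:2312.07120.
\bibitem{Co} G. Contreras, \emph{The Palais--Smale condition on contact type energy levels for convex Lagrangian systems}, Calc. Var. Partial Differential Equations \textbf{27} (2006), 321--395.
\bibitem{FR} A. Figalli and L. Rifford, \emph{Closing Aubry sets I}, Comm. Pure Appl. Math. \textbf{68} (2015), 210--285.
\bibitem{Ir} K. Irie, \emph{Dense existence of periodic Reeb orbits and ECH spectral invariants}, J. Mod. Dyn. \textbf{9} (2015), 357--363.
\bibitem{LR} T. Leighton and S. Rao, \emph{Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms}, J. ACM \textbf{46} (1999), 787--832.
\bibitem{LL} X. Li and Y. Li, \emph{A $C^\infty$ closing lemma for geodesic flows on surfaces via equidistribution in every conformal class}, arXiv:2612.50507.
\bibitem{Mag} F. Maggi, \emph{Sets of finite perimeter and geometric variational problems}, Cambridge University Press, 2012.
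\bibitem{Mai} J. Mai, \emph{A simpler proof of $C^1$ closing lemma}, Sci. Sinica Ser. A \textbf{29} (1986), 1020--1031.
\bibitem{Me} W. J. Merry, \emph{Closed orbits of a charge in a weakly exact magnetic field}, Pacific J. Math. \textbf{247} (2010), 189--212.
\bibitem{Mi} J. A. G. Miranda, \emph{Generic properties for magnetic flows on surfaces}, Nonlinearity \textbf{19} (2006), 1849--1874.
\bibitem{Pu} C. Pugh, \emph{The closing lemma}, Amer. J. Math. \textbf{89} (1967), 956--1009.
\bibitem{PR} C. Pugh and C. Robinson, \emph{The $C^1$ closing lemma, including Hamiltonians}, Ergodic Theory Dynam. Systems \textbf{3} (1983), 261--313.
\bibitem{Ri} L. Rifford, \emph{Closing geodesics in $C^1$ topology}, J. Differential Geom. \textbf{91} (2012), 361--381.
\bibitem{Se} P. D. Seymour, \emph{Packing directed circuits fractionally}, Combinatorica \textbf{15} (1995), 281--288.
\bibitem{Wo} T. Wolff, \emph{A Kakeya-type problem for circles}, Amer. J. Math. \textbf{119} (1997), 985--1026.
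\bibitem{Aub} \emph{$C^2$-generic periodicity and hyperbolicity of Aubry sets}, preprint, arXiv:2612.20702.
\bibitem{Sur} \emph{A smooth closing lemma for geodesic flows on closed surfaces}, preprint, arXiv:2612.39613.
\end{thebibliography}

\end{document}
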